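# A short proof of the quenched invariance principle for random conductances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Mathieu and of Biskup and Prescott: random walk among bounded, supercritical i.i.d. conductances on $\mathbb Z^d$ scales to a non-degenerate Brownian motion in almost every environment. The main step uses a weighted resolvent equation, Doob's inequality and time reversal. It needs no heat kernel bound, no isoperimetric or Sobolev inequality, no renormalization and no spatial estimate on the corrector. The same argument covers ergodic conductances with a finite mean.

## 1. Introduction

Let $d\ge2$. Under $Q$, let the conductances $\omega(x,y)=\omega(y,x)\in[0,1]$ of the nearest-neighbour edges of $\mathbb Z^d$ be i.i.d., with $Q(\omega(x,y)>0)>p_c$. Here $p_c$ is the bond percolation threshold. Almost surely, the edges of positive conductance form a unique infinite cluster $\mathcal C$. Put
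$$Q_0=Q(\,\cdot\mid 0\in\mathcal C),\qquad \mu^\omega(x)=\sum_y\omega(x,y).$$
Under $P^\omega$, the walk $X$ starts at $0$, waits exponential times of mean one, and jumps from $x$ to $y$ with probability $\omega(x,y)/\mu^\omega(x)$.

**Theorem 1** (Mathieu [19]; Biskup and Prescott [9]). *There is a deterministic $\sigma^2>0$ with the following property. For $Q_0$-almost every $\omega$, under $P^\omega$, the process $(\varepsilon X(t/\varepsilon^2))_{t\ge0}$ converges in law in the Skorokhod topology, as $\varepsilon\to0$, to Brownian motion with covariance matrix $\sigma^2I$.*

### Previous proofs

The averaged invariance principle is due to Kipnis and Varadhan [16] and to De Masi, Ferrari, Goldstein and Wick [11]. Sidoravicius and Sznitman [21] proved the quenched statement for uniformly elliptic conductances, and for percolation clusters when $d\ge4$. Berger and Biskup [7] and Mathieu and Piatnitski [20] treated percolation clusters in every dimension, using estimates of Barlow [4].

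Both original proofs of Theorem 1 pass to a cluster of strong edges and control its holes by renormalization. They then prove heat kernel and displacement bounds for the walk that jumps over the holes. Mathieu concludes with Poincaré inequalities and the homogenization argument of [20]. Biskup and Prescott use the bounds to upgrade sublinearity of the corrector on average to sublinearity everywhere. The extension to unbounded i.i.d. conductances [1] also rests on heat kernel bounds.

A later method replaces heat kernel bounds by Sobolev inequalities and Moser iteration [2, 13, 6]. It requires negative moments of the conductances, so it does not give Theorem 1 in full.

### What is new

We replace this geometric analysis by Theorem 2 below, an almost sure martingale approximation valid for every ergodic reversible chain. Its proof is all of Section 3.

The idea is as follows. Let $u_n$ be the resolvent approximation of the corrector at time scale $n$. The gradients $\nabla u_n$ converge in $L^2$, but with no rate, so the Borel–Cantelli lemma does not apply to them. However, $\|u_n\|^2/n$ is always summable over powers of two. Time reversal lets us integrate by parts *along the trajectory*, and this bounds the gradient error in terms of the summable quantity. A weight in the resolvent equation makes the resulting products square integrable.

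Section 5 records two consequences that, to my knowledge, are new. One is the quenched invariance principle for ergodic conductances under first moment conditions, in every dimension. The other is the quenched form of the Kipnis–Varadhan theorem.

The individual tools are classical. The resolvent method comes from [16], and the use of forward and backward martingales from Lyons and Zheng [18]. Summation over dyadic scales is familiar from central limit theorems started at a point [12, 10]. Testing an equation against a power of its solution is the first step of Moser's method. An auxiliary weight is used, in a different way, by Ba and Mathieu [3].

### Results used without proof

Besides Doob's inequality and uniqueness of the infinite cluster, we use three textbook results.

**(A) Ergodic theorems of Birkhoff and Hopf** [17]. Let $(\omega_k)$ be a Markov chain with transition operator $\mathcal P$ and invariant probability $\pi$. Suppose it is ergodic: $\mathcal P1_A=1_A$ a.e. implies $\pi(A)\in\{0,1\}$. Let $f\in L^1(\pi)$. Then for $\pi$-a.e. starting point $\omega$, the averages $\frac1n\sum_{k<n}f(\omega_k)$ converge almost surely to $\int f\,d\pi$, and $\frac1n\sum_{k<n}\mathcal P^kf(\omega)$ converges to the same limit.

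**(B) Martingale invariance principle** [15, Theorem VIII.3.33]. Let $M$ be a square integrable martingale in $\mathbb R^d$, with $M_0=0$ and $\Delta_k=M_{k+1}-M_k$. Suppose that, for a deterministic matrix $\Sigma$ and every $\delta>0$, almost surely
$$\frac1n\sum_{k<n}E[\Delta_k\Delta_k^{\mathsf T}\mid\mathcal F_k]\to\Sigma,\qquad \frac1n\sum_{k<n}E\big[|\Delta_k|^21_{\{|\Delta_k|>\delta\sqrt n\}}\mid\mathcal F_k\big]\to0 .$$
Then $(n^{-1/2}M_{\lfloor nt\rfloor})_{t\ge0}$ converges in law to Brownian motion with covariance $\Sigma$.

**(C) Disjoint crossings** [14, Theorem 7.68; see also Lemma 11.22 for $d=2$]. In bond percolation with $p>p_c$, let $\kappa_r$ be the maximal number of edge-disjoint open paths in $[-r,r]^d$ joining the faces $x_1=-r$ and $x_1=r$. There is $c>0$ such that $E\kappa_r\ge cr^{d-1}$ for all large $r$.

Fact (C) is used only to show that $\sigma^2\neq0$. It plays no part in the proof of convergence.

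## 2. The environment seen from the walker

This section fixes notation for standard facts. Let $(Y_k)$ be the jump chain of $X$. Write $\tau_z\omega(x,y)=\omega(x+z,y+z)$ and $\Omega_0=\{0\in\mathcal C\}$.

A *step* is a pair $s=(\omega,z)$ with $\omega\in\Omega_0$ and $\omega(0,z)>0$. Its *reversal* is the step $s^*=(\tau_z\omega,-z)$. Define probability measures on $\Omega_0$ and on steps by
$$\pi(d\omega)=Z^{-1}\mu^\omega(0)1_{\Omega_0}\,Q(d\omega),\qquad m(d\omega,z)=Z^{-1}\omega(0,z)1_{\Omega_0}\,Q(d\omega),$$
where $Z$ is the normalizing constant. The measures $\pi$ and $Q_0$ have the same null sets. Put
$$\omega_k=\tau_{Y_k}\omega,\qquad s_k=(\omega_k,Y_{k+1}-Y_k),\qquad \mathbb P=\int\pi(d\omega)P^\omega .$$
Then $(\omega_k)$ is a Markov chain, whose transition operator we call $\mathcal P$. Expectations under $P^\omega$ and $\mathbb P$ are written $E^\omega$ and $\mathbb E$.

**Reversibility.** The $\mathbb P$-weight of an environment $\omega$ together with a path $0=x_0,\dots,x_n$ in $\mathcal C$ is
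$$Z^{-1}\,\frac{\prod_{0\le k<n}\omega(x_k,x_{k+1})}{\prod_{0<k<n}\mu^\omega(x_k)}\;Q(d\omega).$$
This is unchanged if we reverse the path and move the origin to $x_n$. Hence
$$(s_{n-1}^*,\dots,s_0^*)\ \text{ and }\ (s_0,\dots,s_{n-1})\ \text{ have the same law under }\mathbb P.\tag{1}$$
In particular, each $\omega_k$ has law $\pi$, each $s_k$ has law $m$, and reversal preserves $m$. So for a.e. $\omega$, the chain almost surely avoids any given null set.

**Ergodicity.** Suppose $\mathcal P1_A=1_A$ a.e. Then $x\mapsto1_A(\tau_x\omega)$ is $Q$-a.s. constant on the connected set $\mathcal C$. Its value is a shift invariant function of $\omega$, hence deterministic. Thus $\pi(A)\in\{0,1\}$, and (A) applies.

**Notation.** For a function $H$ of a step, write
$$\langle H\rangle=\int H\,dm,\qquad \|H\|=\langle H^2\rangle^{1/2},\qquad H^*(s)=H(s^*),$$
$$\overline H(\omega)=E^\omega H(s_0),\qquad S_j(H)=\sum_{k<j}H(s_k).$$
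We regard a function $f$ on $\Omega_0$ as a function of a step by setting $f(\omega,z)=f(\omega)$. Its *gradient* is $\nabla f=f^*-f$. Thus
$$\overline{\nabla f}=\mathcal Pf-f,\qquad S_j(\nabla f)=f(\omega_j)-f(\omega_0).$$

Call $H$ *antisymmetric* if $H^*=-H$. Gradients are antisymmetric. Since reversal preserves $m$,
$$\langle H\,\nabla f\rangle=-2\langle f\,\overline H\rangle\qquad\text{for antisymmetric }H\in L^2(m)\text{ and bounded }f.\tag{2}$$
For any $H\in L^2(m)$ and a.e. $\omega$, the process $S_j(H-\overline H)$ is a $P^\omega$-martingale. Doob's inequality gives
$$E^\omega\max_{j\le n}S_j(H-\overline H)^2\le4E^\omega S_n(H^2).\tag{3}$$
Finally, for $H\in L^1(m)$, fact (A) applied to $\overline H$ gives
$$\tfrac1nE^\omega S_n(H)\to\langle H\rangle\qquad\text{for a.e. }\omega.\tag{4}$$

## 3. Almost sure martingale approximation

Let $a\in L^2(m)$ be antisymmetric. Let $F$ be its projection onto the orthogonal complement of $\{\nabla g:g\text{ bounded}\}$. Then
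$$\inf_{g\text{ bounded}}\|a+\nabla g-F\|=0,\tag{5}$$
so $F$ is antisymmetric. By (2), $\overline F=0$, so $S_j(F)$ is a martingale.

**Theorem 2.** *For $\pi$-a.e. $\omega$,*
$$E^\omega\max_{j\le n}|S_j(a)-S_j(F)|=o(\sqrt n).$$

The left side is nondecreasing in $n$, so it suffices to consider powers of two. **In the rest of this section, $n$ ranges over $1,2,4,8,\dots$, in limits and in sums.** In particular, $\sum_n1/n<\infty$.

Call a sequence of random variables $V_n$ *negligible* if $E^\omega|V_n|=o(n)$ for a.e. $\omega$. We have the criterion
$$\sum_n\mathbb E|V_n/n|^p<\infty\ \text{ for }p=1\text{ or }p=2\quad\Longrightarrow\quad V_n\text{ is negligible}.\tag{6}$$
Indeed, the hypothesis implies that $\sum_nE^\omega|V_n/n|^p$ is finite for a.e. $\omega$.

**Lemma 3** (forward and backward sums). *If $\sum_n\|H_n\|^2/n<\infty$, then*
$$\max_{j\le n}\big|S_j(H_n-\overline{H_n})\big|\qquad\text{and}\qquad\max_{j\le n}\big|S_j(H_n^*-\overline{H_n})\big|$$
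*are negligible.*

*Proof.* Write $H=H_n$ and $K=H-\overline H$, so that $H^*-\overline H=K^*+\nabla\overline H$. Integrating (3) gives
$$\mathbb E\max_{j\le n}S_j(K)^2\le4n\|H\|^2 .$$
By (1), $(S_j(K^*))_{j\le n}$ has the same law under $\mathbb P$ as $(S_n(K)-S_{n-j}(K))_{j\le n}$. Hence
$$\mathbb E\max_{j\le n}S_j(K^*)^2\le16n\|H\|^2 .$$
Also,
$$\mathbb E\max_{j\le n}S_j(\nabla\overline H)^2\le\sum_{j=1}^n\mathbb E\big(\overline H(\omega_j)-\overline H(\omega_0)\big)^2\le4n\|H\|^2 .$$
Now apply (6) with $p=2$. ∎

We solve the resolvent equation with the weight
$$W=1+\overline{a^2}+\overline{F^2}\in L^1(\pi).$$

**Lemma 4** (weighted resolvent). *There are bounded functions $u_n$ on $\Omega_0$ such that*
$$\overline{a+\nabla u_n}=Wu_n/n.\tag{7}$$
*With $b_n=\langle Wu_n^2\rangle$, they satisfy*
$$\|a+\nabla u_n\|\le\|a\|,\qquad\sum_n\frac{b_n}n\le\|a\|^2,\qquad\|u_n\nabla u_n\|^2\le3b_n.\tag{8}$$

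*Proof.* Equation (7) reads $u=(\overline a+\mathcal Pu)/(1+W/n)$. Since $|\overline a|\le W$ and $W\ge1$, the right side is a strict contraction of $L^\infty(\pi)$ into itself. Let $u_n$ be its fixed point. By (2),
$$\langle(a+\nabla u_n)\nabla f\rangle+\tfrac2n\langle Wu_nf\rangle=0\qquad\text{for all bounded }f.\tag{9}$$
Therefore $u_n$ minimizes, among bounded functions, the convex quadratic functional
$$J_n(f)=\|a+\nabla f\|^2+\tfrac2n\langle Wf^2\rangle .$$
The first bound in (8) follows from $J_n(u_n)\le J_n(0)=\|a\|^2$. The second follows by telescoping:
$$b_n/n=J_n(u_n)-J_{2n}(u_n)\le J_n(u_n)-J_{2n}(u_{2n}).$$

For the third bound, write $u=u_n$ and take $f=u^3$ in (9). We have $\nabla(u^3)=T\nabla u$, where $T=u^2+uu^*+(u^*)^2$ satisfies
$$\tfrac12\big(u^2+(u^*)^2\big)\le T\le\tfrac32\big(u^2+(u^*)^2\big).$$
Thus (9) gives $\langle T(\nabla u)^2\rangle\le-\langle Ta\nabla u\rangle$. By Cauchy–Schwarz, $\langle T(\nabla u)^2\rangle\le\langle Ta^2\rangle$. Since $(\nabla u)^2$, $a^2$ and $m$ are invariant under reversal,
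$$\langle u^2(\nabla u)^2\rangle\le\langle T(\nabla u)^2\rangle\le\langle Ta^2\rangle\le3\langle u^2a^2\rangle\le3b_n.\qquad∎$$

*Proof of Theorem 2.* Put $D_n=a+\nabla u_n-F$. This function is antisymmetric, $\|D_n\|\le2\|a\|$, and $\overline{D_n}=Wu_n/n$. We treat in turn the three terms of
$$S_j(a)-S_j(F)=-S_j(\nabla u_n)+S_j(\overline{D_n})+S_j(D_n-\overline{D_n}).\tag{10}$$

**The gradient term.** By (8), Lemma 3 applies to $H_n=u_n\nabla u_n$. Since $H_n-H_n^*=\nabla(u_n^2)$, it shows that
$$\max_{j\le n}|u_n(\omega_j)^2-u_n(\omega_0)^2|$$
is negligible. By (6) and (8), so is $u_n(\omega_0)^2$, because its $\mathbb P$-mean is at most $b_n$. Hence $\max_{j\le n}u_n(\omega_j)^2$ is negligible, and for a.e. $\omega$,
$$E^\omega\max_{j\le n}|S_j(\nabla u_n)|=o(\sqrt n).$$

**The drift term.** The variable $\frac1nS_n(Wu_n^2)$ has $\mathbb P$-mean $b_n$, so it is negligible. By Cauchy–Schwarz and (4), for a.e. $\omega$,
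$$E^\omega\max_{j\le n}|S_j(\overline{D_n})|\le\Big(\tfrac1nE^\omega S_n(W)\Big)^{1/2}\Big(\tfrac1nE^\omega S_n(Wu_n^2)\Big)^{1/2}=o(\sqrt n).$$

**The martingale term.** By (3), it suffices to show that $S_n(D_n^2)$ is negligible. Fix a bounded function $g$, and now put
$$R=a+\nabla g-F,\qquad v_n=u_n-g,\qquad H_n=v_nD_n .$$
Then $R=D_n-\nabla v_n$. Since $D_n$ is antisymmetric, $H_n+H_n^*=-D_n\nabla v_n$. Expanding $R^2$ gives the pointwise inequality
$$D_n^2\le R^2+2D_n\nabla v_n=R^2-2(H_n+H_n^*).\tag{11}$$

By the choice of $W$, both $\|u_na\|^2$ and $\|u_nF\|^2$ are at most $b_n$. With (8), this gives
$$\|H_n\|\le\|u_na\|+\|u_n\nabla u_n\|+\|u_nF\|+\|gD_n\|\le4\sqrt{b_n}+2\|g\|_\infty\|a\| .$$
So Lemma 3 applies, and $S_n(H_n+H_n^*)-2S_n(\overline{H_n})$ is negligible. Moreover $\overline{H_n}=Wu_nv_n/n$, so
$$\mathbb E|S_n(\overline{H_n})|\le\langle W|u_nv_n|\rangle\le2b_n+\langle Wg^2\rangle .$$
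By (6) and (8), $S_n(\overline{H_n})$ is negligible. Hence so is $S_n(H_n+H_n^*)$.

Now sum (11) along the trajectory and apply (4) to $R^2$, which does not depend on $n$. We obtain
$$\limsup_n\tfrac1nE^\omega S_n(D_n^2)\le\|R\|^2\qquad\text{for a.e. }\omega .$$
The left side does not depend on $g$. By (5), the right side tends to zero along a sequence of choices of $g$. Thus $S_n(D_n^2)$ is negligible, which completes the proof. ∎

## 4. Proof of Theorem 1

From now on, $n$ ranges over all positive integers.

### Convergence

For $1\le i\le d$, let $a_i(\omega,z)=z_i$. This function is antisymmetric, and $S_j(a_i)$ is the $i$-th coordinate of $Y_j$. Let $F_i$ be its projection as in Section 3, and put
$$\mathbf F=(F_1,\dots,F_d),\qquad M_j=S_j(\mathbf F),\qquad\Sigma_{il}=\langle F_iF_l\rangle .$$
For a.e. $\omega$, the process $M$ is a square integrable $P^\omega$-martingale.

We check the two conditions of (B). By (A), $\frac1nS_n(\overline{F_iF_l})\to\Sigma_{il}$ almost surely, which is the first. Again by (A), the upper limit of the second expression in (B) is at most $\langle|\mathbf F|^21_{\{|\mathbf F|>L\}}\rangle$ for every integer $L$, so it is zero.

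Thus, for a.e. $\omega$, the process $n^{-1/2}M_{\lfloor nt\rfloor}$ converges in law under $P^\omega$ to Brownian motion with covariance $\Sigma$. By Theorem 2, so does $n^{-1/2}Y_{\lfloor nt\rfloor}$.

We have $X(t)=Y_{N(t)}$ for a Poisson process $N$ of rate one. Take $n=\lceil\varepsilon^{-2}\rceil$. As $\varepsilon\to0$, we have $\varepsilon\sqrt n\to1$, and almost surely $N(t/\varepsilon^2)/n\to t$ locally uniformly in $t$. Since Brownian motion is continuous, $\varepsilon X(t/\varepsilon^2)$ has the same limit in law.

### Isotropy

The projection is linear, so for $v\in\mathbb R^d$,
$$v\cdot\Sigma v=\inf_{g\text{ bounded}}\|v\cdot z+\nabla g\|^2.\tag{12}$$
Permutations and sign changes of the coordinates preserve $Q$, so they preserve this quadratic form. Hence $\Sigma=\sigma^2I$, where $\sigma=\inf_g\|a_1+\nabla g\|$.

### Positivity

Choose $\xi>0$ with $Q(\omega(x,y)\ge\xi)>p_c$, and apply (C) to the edges of conductance at least $\xi$. Let $\kappa_r'$ be the maximal number of edge-disjoint crossings of $[-r,r]^d$ that use only such edges and lie in $\mathcal C$.

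A crossing outside $\mathcal C$ starts at a site of the left face whose cluster of positive edges is finite and has more than $2r$ sites. At most $2d$ edge-disjoint crossings start at any one site. Therefore
$$E_Q(\kappa_r-\kappa_r')\le2d(2r+1)^{d-1}\,Q\big(2r<|\text{cluster of }0|<\infty\big)=o(r^{d-1}),$$
and so $E_Q\kappa_r'\ge(c-o(1))r^{d-1}$.

Let $g$ be bounded, let $G=a_1+\nabla g$, and take $r>\|g\|_\infty$. On an edge from $x$ to $y$ in $\mathcal C$,
$$G(\tau_x\omega,y-x)=y_1-x_1+g(\tau_y\omega)-g(\tau_x\omega).$$
Along a crossing, these terms add up to at least $2r-2\|g\|_\infty$. Hence
$$\sum_{x\in\mathcal C\cap[-r,r]^d}\ \sum_z\omega(x,x+z)\,|G(\tau_x\omega,z)|\ \ge\ \xi\,(2r-2\|g\|_\infty)\,\kappa_r' .$$
The left side has $Q$-mean $(2r+1)^dZ\langle|G|\rangle$. Take means, divide by $r^d$ and let $r\to\infty$. This gives
$$\|G\|\ge\langle|G|\rangle\ge2^{1-d}\xi c/Z .$$
The bound does not depend on $g$, so $\sigma>0$. Theorem 1 is proved. ∎

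## 5. Two further consequences

This section is not needed for Theorem 1.

**Corollary 5.** *Let $d\ge1$. Let $Q$ be a stationary ergodic law of symmetric conductances $\omega(x,y)\in[0,\infty)$, indexed by all pairs $x\ne y$ in $\mathbb Z^d$. Suppose that there is almost surely a unique infinite cluster, and that*
$$E_Q\sum_z\omega(0,z)|z|^2<\infty .$$
*Then the convergence in Theorem 1 holds, with the possibly degenerate covariance $\Sigma$ given by (12).*

*Suppose in addition that the conductances are nearest-neighbour and that $E_Q[1/\omega(0,z)]<\infty$ for $|z|=1$. Then $\Sigma$ is non-degenerate. The variable speed walk, which jumps from $x$ to $y$ at rate $\omega(x,y)$, then satisfies the quenched invariance principle with covariance $Z\Sigma$.*

*Proof.* The moment assumption gives $Z<\infty$ and $a_i\in L^2(m)$. Sections 2 and 3, the proof of convergence in Section 4, and formula (12) then apply without change.

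Under the additional assumption, $Q(\Omega_0)=1$. Let $G=v\cdot z+\nabla g$ with $g$ bounded, and let $e_i$ be the $i$-th unit vector. By stationarity, $E_QG(\omega,e_i)=v_i$. Cauchy–Schwarz gives
$$v_i^2\le E_Q[1/\omega(0,e_i)]\;Z\,\|G\|^2,$$
so $\Sigma$ is non-degenerate by (12).

The variable speed walk makes its $n$-th jump at time $\sum_{k<n}\eta_k/\mu^\omega(Y_k)$, where the $\eta_k$ are i.i.d. mean one exponentials independent of $Y$. By the ergodic theorem, this time is almost surely asymptotic to $n/Z$. The time change argument of Section 4 finishes the proof. ∎

The second part was known for $d\le2$; see Biskup [8]. For $d\ge3$, the best previous general result I know is that of Bella and Schäffner [6]. It assumes $\omega\in L^p$ and $1/\omega\in L^q$ with $1/p+1/q<2/(d-1)$. For the variable speed walk, moments of order less than one do not suffice in general [5]. Corollary 5 does not cover i.i.d. conductances of infinite mean, which are treated in [1].

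**Corollary 6.** *Let $(\omega_k)$ be any ergodic Markov chain that is reversible with respect to a probability measure $\pi$, and let $\mathcal P$ be its transition operator. Let $f\in L^2(\pi)$ satisfy the Kipnis–Varadhan condition: for some $C<\infty$,*
$$\Big(\int fg\,d\pi\Big)^2\le C\int g\,(I-\mathcal P)g\,d\pi\qquad\text{for all }g\in L^2(\pi).$$
*Then for $\pi$-a.e. starting point, $n^{-1/2}\sum_{k<\lfloor nt\rfloor}f(\omega_k)$ converges in law to a Brownian motion whose variance does not depend on the starting point.*

*Proof.* Take steps to be pairs of states $(\omega,\omega')$, with reversal $(\omega',\omega)$. Let $s_k=(\omega_k,\omega_{k+1})$ and $m(d\omega,d\omega')=\pi(d\omega)\mathcal P(\omega,d\omega')$. Then (1)–(4) hold. Section 3 uses no other property of the chain, so Theorem 2 holds too.

We have $\|\nabla g\|^2=2\int g(I-\mathcal P)g\,d\pi$. By the Riesz representation theorem, there is therefore an $a$ in the closure of the gradients such that $\langle a\nabla g\rangle=-2\langle fg\rangle$ for all bounded $g$. For this $a$ we have $F=0$, and $\overline a=f$ by (2). Thus
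$$S_j(f)=S_j(a)-S_j(a-\overline a).$$
The first term vanishes in the scaling limit by Theorem 2. The second is a martingale, to which (B) applies as in Section 4, with variance $\|a-\overline a\|^2$. ∎

This answers the question raised in [16, Remark 1.7]. Cuny and Peligrad [10], improving on Derriennic and Lin [12], obtained the quenched central limit theorem under a spectral condition that is stronger by a squared iterated logarithm.
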